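\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sp}{Sp}

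\begin{document}

\title[Frobenius traces and monodromy over $p$-adic fields]
{Monodromy of families over $p$-adic fields in terms of Frobenius traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a number field, a family of abelian varieties is determined up to isogeny
by the Frobenius traces of its fibres. This rests on Chebotarev's theorem and
the isogeny theorem, both of which fail over a $p$-adic field. We show that
over such a field the traces on $p$-adic cohomology still determine the
geometric monodromy group of any smooth projective family, up to isogeny.
They determine an abelian scheme with full symplectic monodromy up to isogeny
and quadratic twist. No assumption is made on the reduction of the family or
of its base.
\end{abstract}

\maketitle

How much do the Galois representations of its fibres know about a family?
Over a $p$-adic field there are reasons to expect little. A curve may have
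connected covers in which every closed point splits completely \cite{Sai}.
Homomorphisms of Tate modules need not come from homomorphisms of elliptic
curves \cite[\S3.5]{LT}. And for $\ell\ne p$, the $\ell$-adic representations
of the fibres are locally constant \cite{Kis}. We show that for $\ell=p$ the
traces nevertheless recover the global monodromy.

Throughout, $K$ is a finite extension of $\Q_p$, and $\C_p$ is the completion of
$\bar K$. We write $G_L=\Gal(\bar K/L)$ and fix a field embedding
$\bar K\hookrightarrow\C$. Let $X/K$ be a smooth geometrically connected variety,
with Berkovich space $X^\an$. Let $f\colon Y\to X$ and $f'\colon Y'\to X$ be smooth
projective morphisms, and put
$$
  V=R^if_*\Q_p,\qquad V'=R^{i'}f'_*\Q_p .
$$
For $L/K$ finite and $y\in X(L)$, the stalk $V_y$ is a representation of $G_L$.
We write $M(V)$ for the identity component of the Zariski closure of the image
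of $\pi_1(X_{\bar K})$. It is the base change to $\Q_p$ of the $\Q$-group $M_B(V)$
defined in the same way by the monodromy over $X(\C)$, and it is semisimple
\cite[4.2.9]{Del}. The same notation applies to $V\oplus V'$.

Say that $V$ and $V'$ \emph{have the same Frobenius traces} if
$\tr(\sigma|V_y)=\tr(\sigma|V'_y)$ for all finite $L/K$, all $y\in X(L)$ and all
lifts $\sigma\in G_L$ of Frobenius.

\begin{theorem}\label{main}
\leavevmode
\begin{itemize}
\item[(i)] Suppose that at every closed point $y$, each irreducible constituent
of $V_y$ is also a constituent of $V'_y$. Then the projection
$M(V\oplus V')\to M(V')$ is an isogeny.
\item[(ii)] If $V$ and $V'$ have the same Frobenius traces, then both projections
$$M(V)\longleftarrow M(V\oplus V')\longrightarrow M(V')$$
are isogenies. In particular, $\Lie M(V)\cong\Lie M(V')$ as local systems on $X$.
\end{itemize}
\end{theorem}

For abelian schemes this gives an isogeny theorem, and for elliptic curves an
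exact criterion. We write $A^\chi$ for the twist of $A$ by a character
$\chi\colon\pi_1(X)\to\{\pm1\}$.

\begin{theorem}\label{abelian}
Let $Y=A$ and $Y'=B$ be abelian schemes, and $i=i'=1$. Suppose that $A$ has
relative dimension $g\ge1$ and $M(V)=\Sp_{2g}$. (For $g=1$ this says that $A$ is
not isotrivial.)
\begin{itemize}
\item[(i)] If $V$ and $V'$ have the same Frobenius traces, then $B$ is isogenous
over $X$ to $A^\chi$ for some $\chi$.
\item[(ii)] When $g=1$, they have the same Frobenius traces if and only if $B$ is
isogenous to $A^\chi$ for a $\chi$ that is trivial at every closed point.
\item[(iii)] When $g=1$ and $X$ is open in $\mathbb P^1$, they have the same
Frobenius traces if and only if $A$ and $B$ are isogenous.
\end{itemize}
\end{theorem}

Theorem \ref{main} fails if the traces are given only on a small disc; see the
example at the end. If the representations themselves are given, any disc
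will do:

\begin{theorem}\label{local}
Suppose $V_y\cong V'_y$ for all closed points $y$ in some non-empty open subset
of $X^\an$.
\begin{itemize}
\item[(i)] The conclusion of Theorem \ref{main}(ii) holds. So does that of
Theorem \ref{abelian}(i), in its setting.
\item[(ii)] If $M_B(V)_\R$ has no compact simple factor, then $V$ and $V'$ become
isomorphic on a finite \'etale cover of $X_{\bar K}$.
\end{itemize}
\end{theorem}

Another consequence is that local constancy always fails at $\ell=p$ when the
monodromy is infinite, even after semisimplification.

\begin{corollary}\label{constant}
Suppose that for every finite $L/K$, each $x\in X(L)$ has a neighbourhood $\Omega$
in $X_L^\an$ such that $V_y$ and $V_x|_{G_{L'}}$ have the same semisimplification
for all finite $L'/L$ and $y\in\Omega(L')$. Then $V$ has finite geometric monodromy.
\end{corollary}

\begin{notation}
Put $U=V\oplus V'$, $M=M(U)$ and $\m=\Lie M$, and let $\n\subset\m$ be the ideal
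that acts as zero on $V'$. Both are local subsystems of $\End U$ on $X$, and both
are semisimple Lie algebras. We allow $V'=0$.

Let $(\cE,\nabla,F^\bullet)$ be the relative de Rham cohomology corresponding to
$U$. For $y\in X(L)$, the Hodge--Tate decomposition
$$
  U_y\otimes\C_p=\bigoplus_a \gr^a_F\cE_y\otimes_L\C_p(-a)
$$
is a grading, with the $a$th summand in degree $a$. It induces gradings on
$\m_y\otimes\C_p$ and $\n_y\otimes\C_p$. We write $\m_y^-$ and $\n_y^-$ for the sums
of the parts of negative degree.
\end{notation}

All of the above rests on the fact that ramified points see part of the global
monodromy:

\begin{theorem}\label{test}
Let $K_1/K$ be finite. Every $x\in X(K_1)$ is a $p$-adic limit of points
$y\in X(K_y)$, with $K_y/K_1$ totally ramified of odd degree, such that
\begin{equation}\label{star}
  \m_y^-\text{ preserves }W\otimes\C_p
  \text{ for every $G_{K_y}$-subrepresentation }W\subset U_y .\tag{$*$}
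\end{equation}
\end{theorem}

\begin{remark}
The closest earlier arguments are those of Lawrence--Venkatesh \cite{LV} and
Maulik--Poonen \cite{MP}. From the first we take the comparison of $p$-adic and
complex period maps through their common Taylor series. From the second we take
the idea that a finite-dimensional space of $p$-adic power series can be tested
at a single point of a large extension (Lemma \ref{eval}). Shimizu's monodromy
theorem \cite{Shi} replaces the good reduction hypotheses of those papers.
The link between ordinary behaviour and rationality of the Hodge--Tate
filtration, which lies behind Proposition \ref{global}, appears for Siegel
varieties in \cite{Sch2}.

To our knowledge the results above are new, although we do not know of a place
where they were formally conjectured. We do not prove that traces determine $V$
itself on a finite cover for an arbitrary monodromy group, and we do not treat
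local systems that do not come from geometry.
\end{remark}

\section*{Proof of Theorem \ref{test}}

We use three results from $p$-adic Hodge theory.

\begin{itemize}
\item[(H1)] The local system $U$ is de Rham, and $D_\dR(U)=(\cE,\nabla,F^\bullet)$,
compatibly with pull-backs and products \cite[Thm.~8.8]{Sch}.
A local system that is de Rham at one closed point is de Rham
\cite[Thm.~3.9]{LZ}. In particular, $\m$ and $\n$ are de Rham.

\item[(H2)] There are a finite extension $L/K_1$ and a polydisc
$\Omega\subset X_L^\an$ centred at $x$ on which $U$ is horizontal semistable
\cite{Shi}. Write $L_0$ for the maximal unramified subextension of $L/\Q_p$.
Thus there is a $(\varphi,N)$-module $D$ over $L_0$ with a horizontal
isomorphism $D\otimes_{L_0}\mathcal O_\Omega\cong\cE|_\Omega$. Specialising the
comparison isomorphism at $y\in\Omega(L')$, for $L'/L$ finite, shows that $U_y$ is
semistable with
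$$D_\st(U_y)=D\otimes_{L_0}L'_0\ \subset\ \cE_y .$$

\item[(H3)] For a de Rham local system $T$, the pro-\'etale sheaf
$T\otimes\widehat{\mathcal O}$ has an increasing Hodge--Tate filtration by local
direct summands \cite[Prop.~7.9]{Sch}, \cite[\S2.2]{CS}. At a closed point its
$b$th step is the sum of the parts of degree at most $b$.
\end{itemize}

Let $H$ be the rational variation of Hodge structure on $X(\C)$ corresponding to
$U$ (a sum of two pure ones). Let $\n_B\subset\m_B\subset\End H$ be the Betti
forms of $\n\subset\m$.

\begin{lemma}\label{real}
The local systems $\m_B$ and $\n_B$ are subvariations of Hodge structure of weight
zero. For $y\in X(\bar K)$, the isomorphism $\cE_y\otimes\C\cong H_y\otimes\C$
identifies $D_\dR(\m_y)\otimes\C$ with $\m_{B,y}\otimes\C$, and likewise for $\n$.
\end{lemma}

\begin{proof}
We may enlarge $K$ and pass to a finite \'etale cover, so that the Zariski closure
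of the geometric monodromy is connected. Let $I^a\subset H_y^{\otimes a}$ be the
space of monodromy invariants. The group $M_B(U)$ is reductive and preserves a
non-degenerate bilinear form. By \cite[Prop.~3.1]{DM}, therefore,
\begin{equation}\label{fix}
  \m_{B,y}=\{\xi\in\End H_y : \xi I^a=0\text{ for all }a\},
\end{equation}
and finitely many $a$ suffice.

Now $H^{\otimes a}$ is a sum of K\"unneth summands of the relative cohomology of
fibre products of copies of $Y$ and $Y'$. By the theorem of the fixed part
\cite[4.1.1]{Del}, the invariants in each summand are the image of the cohomology
of a smooth compactification of the total space. This description makes sense
in all three cohomology theories. It is compatible with the comparison
isomorphisms, and it shows that $I^a$ is a Hodge substructure. The claims for
$\m$ follow from \eqref{fix}; the weight is zero because $\m$ preserves $V$ and
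$V'$. Those for $\n$ follow by taking the kernel of the action on $V'$.
\end{proof}

\begin{lemma}\label{eval}
Let $L/K_1$ be finite, and let $\cA$ be a finite-dimensional $L$-vector space of
power series in $T_1,\dots,T_d$ that converge near $0$. There are points
$y\in K_y^d$ arbitrarily close to $0$ such that evaluation at $y$ is injective on
$\cA$, where $K_y/K_1$ and $LK_y/L$ are totally ramified of odd degree.
\end{lemma}

\begin{proof}
Order the monomials lexicographically, with $T_d$ most significant. Choose a
basis $g_1,\dots,g_s$ of $\cA$ whose least monomials are distinct, and let $R$
exceed all exponents in these monomials. Then
$$
  g_\nu(t,t^R,\dots,t^{R^{d-1}})=c_\nu t^{n_\nu}+(\text{higher terms}),
$$
with $c_\nu\in L^\times$ and the $n_\nu$ distinct.

Let $e$ be an odd prime greater than $[L:K_1]$ and all the $n_\nu$. Let $\pi$ be a
uniformiser of $K_1$, and put $K_y=K_1(\pi^{1/e})$ and $t=\pi^b\pi^{1/e}$. For
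large $b$, the value of $g_\nu$ at $y=(t,t^R,\dots)$ has valuation
$v(c_\nu)+n_\nu v(t)$. These valuations are distinct modulo $v(L^\times)$, so the
values are linearly independent over $L$.
\end{proof}

We now prove the theorem. Take $L$, $\Omega$ and $D$ as in (H2). After shrinking
$\Omega$, we may assume that it is a polydisc in \'etale coordinates $T_1,\dots,T_d$
at $x$ defined over $K_1$, and that all the bundles $(\wedge^w\cE)/F^k$ are free on
it. Choose bases, and let $\cA$ be the $L$-span of the matrix entries of the maps
$$
  \wedge^wD\otimes_{L_0}\mathcal O_\Omega\longrightarrow(\wedge^w\cE)/F^k .
$$
Only finitely many different maps occur, so $\cA$ is finite-dimensional. Take $y$
as in Lemma \ref{eval} and put $L'=LK_y$, so that $L'_0=L_0$.

Let $W\subset U_y$ be a subrepresentation of dimension $w>0$. Its restriction to
$G_{L'}$ is semistable, and $D_\st(W)\subset D$ by (H2). Let $s\in\wedge^wD$ span
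$\wedge^wD_\st(W)$, and view $s$ as a horizontal section of $\wedge^w\cE$ on
$\Omega$. Let $k$ be maximal with $s(y)\in F^k$. The coordinates of $s$ modulo $F^k$
lie in $\cA$ and vanish at $y$, so they vanish identically. Hence $s$ is a
section of $F^k$.

In particular, the formal horizontal section through $s(y)$ lies in $F^k$. This
statement is algebraic, so it persists after extending scalars to $\C$. The flat
section through $s(y)$ on the universal cover of $X(\C)$ therefore lies in $F^k$
near the base point, and by analytic continuation it does so everywhere. Thus
$\gamma s(y)\in F^k_y$ for all $\gamma\in\pi_1(X(\C),y)$. Passing to the Zariski
closure and its Lie algebra, and using Lemma \ref{real}, we get
$$
  D_\dR(\m_y)\cdot s(y)\subset F_y^k .
$$
So for $a<0$, the space $\gr^aD_\dR(\m_y)$ sends the class of $s(y)$ in $\gr^k$ to
zero in $\gr^{k+a}$. Under the Hodge--Tate decomposition, this says that $\m_y^-$
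annihilates the line $\wedge^wW\otimes\C_p$. Hence it preserves $W\otimes\C_p$.
\hfill\qed

\section*{Proof of Theorem \ref{main}}

\begin{lemma}\label{zero}
If $\n_y^-=0$ for some $y\in X(\bar K)$, then $\n=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{real} and Hodge symmetry, $\n_B$ has type $(0,0)$. Its monodromy
preserves a lattice and a definite form (the polarisation), so it is finite.
The connected group $M$ therefore acts trivially on $\n$. So $\n$ is central in
the semisimple algebra $\m$.
\end{proof}

\begin{proposition}\label{global}
Suppose that for all $y$ in a $p$-adically dense subset of $X(\bar K)$ there is a
flag of $\Q_p$-subspaces $0=W_0\subset\dots\subset W_r=V_y$ with
$$
  \n_y^-(W_j\otimes\C_p)\subset W_{j-1}\otimes\C_p\qquad(1\le j\le r).
$$
Then $\n=0$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the image of $\pi_1(X_{\bar K})$ in the automorphism group of a stalk
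of $U$. Let $X_n$ run through the corresponding connected finite Galois covers of
$X_{\C_p}$, and put $\widetilde X=\varprojlim X_n^\an$. Then
$\widetilde X/\Gamma=X_{\C_p}^\an$. Over $\widetilde X$, the local system $\n$ is
constant, with value a semisimple Lie algebra $\n_0$ over $\Q_p$. By (H3), the step
$-1$ of its Hodge--Tate filtration defines a continuous $\Gamma$-equivariant map
to a Grassmannian,
$$
  \Phi\colon\widetilde X\longrightarrow\Gr(\n_0)^\an_{\C_p},
$$
whose value at a point above $y\in X(\bar K)$ is $\n_y^-$. Fix a finite extension
$E/\Q_p$ that splits $\n_0$.

\emph{Step 1: $\Phi$ takes values in $\Gr(\n_0)(E)$.}
Let $y$ be as in the statement, choose a point above it, and identify $\n_y$ with
$\n_0$. Let $\mathfrak u\subset\n_0$ be the subalgebra of elements that send each
$W_j$ into $W_{j-1}$. By hypothesis $\n_y^-\subset\mathfrak u\otimes\C_p$. As $\n_0$
acts faithfully on $V_y$, the algebra $\mathfrak u$ is the Lie algebra of a
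unipotent group. This group fixes an $E$-point of the variety of Borel
subalgebras \cite[Prop.~15.2]{Bor}. So there is a Borel subalgebra
$\mathfrak b\subset\n_0\otimes E$ with
$$
  \n_y^-\subset[\mathfrak b,\mathfrak b]\otimes_E\C_p .
$$
The part $\mathfrak p$ of degree $\le0$ in $\n_0\otimes\C_p$ is parabolic, with
nilradical $\n_y^-$. Taking orthogonal complements for the Killing form gives
$\mathfrak b\otimes_E\C_p\subset\mathfrak p$. Thus $\mathfrak p$ is a standard
parabolic of a split algebra, so $\mathfrak p$ and $\n_y^-$ are defined over $E$.

These points $y$ are dense in $X_{\C_p}^\an$. The quotient map by $\Gamma$ is open,
so the points above them are dense in $\widetilde X$. The set $\Gr(\n_0)(E)$ is
compact, hence closed, and Step 1 follows.

\emph{Step 2: $\widetilde X$ is connected.}
If a profinite group acts on a compact Hausdorff space with connected quotient,
it permutes the connected components transitively. So for a compact connected
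set $Z\subset X_n^\an$, each component of its preimage in $\widetilde X$ maps onto
$Z$. Now $X_n^\an$ is path-connected \cite[Thms.~3.2.1, 3.4.8]{Ber}. Hence a
connected component of $\widetilde X$ maps onto every $X_n^\an$. It is therefore
dense, and being closed it is all of $\widetilde X$.

\emph{Step 3.}
Since $\Gr(\n_0)(E)$ is totally disconnected, $\Phi$ is constant. Its value is
stable under $\Gamma$, hence under $M$. It is thus a nilpotent ideal of
$\n_0\otimes\C_p$, and so it is zero. Now apply Lemma \ref{zero}.
\end{proof}

We can now prove the theorem.

(i) Let $y\in X(K_y)$ satisfy \eqref{star}, and let $W_\bullet$ be a composition
series of the $G_{K_y}$-representation $V_y$. The hypothesis on constituents is
preserved by restriction to open subgroups. So each $W_j/W_{j-1}$ is isomorphic
to a subquotient $W'/W''$ of $V'_y$. Fix an isomorphism, and consider the
subrepresentation
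$$
  Z=\{(v,v')\in W_j\oplus W' : \text{the classes of $v$ and $v'$ correspond}\}
  \subset U_y .
$$
It projects onto $W_j$ and meets $V_y$ in $W_{j-1}$. By \eqref{star}, every
$\xi\in\n_y^-$ preserves $Z\otimes\C_p$. Since $\xi(v,v')=(\xi v,0)$, we get
$$
  \xi(W_j\otimes\C_p)\subset W_{j-1}\otimes\C_p .
$$
Such points $y$ are dense by Theorem \ref{test}, so $\n=0$ by
Proposition \ref{global}. The surjection $M\to M(V')$ is therefore an isogeny.

(ii) Let $y\in X(L)$. An element of $G_L$ that induces a positive power of
Frobenius is a lift of Frobenius for an unramified extension of $L$, and such
elements are dense in $G_L$. So $V_y$ and $V'_y$ have the same character, and hence
the same semisimplification. Apply (i) in both directions.
\hfill\qed

\section*{Proof of Corollary \ref{constant}}

Given $x\in X(L)$, work over $L$ and take for $Y'$ the constant family with fibre
$Y_x$. Then $\n=\Lie M(V)$. The argument in (i) above gives a flag as in
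Proposition \ref{global} at points $y$ arbitrarily close to $x$. The existence of
this flag is a property of $V$ and $y$ alone. As $x$ is arbitrary,
Proposition \ref{global} with $V'=0$ gives $\Lie M(V)=0$.
\hfill\qed

\section*{Proof of Theorem \ref{abelian}}

(i) The ranks of $V$ and $V'$ agree. By Theorem \ref{main}(ii), and because
$\Sp_{2g}$ is simply connected, $M=\Sp_{2g}$ and it acts non-trivially on $V'$. Its
only non-trivial representation of dimension $2g$ is the standard one.

So on a connected finite \'etale cover of $X_\C$, the homomorphisms between the
rational Betti local systems of $A$ and $B$ form a line, spanned by an
isomorphism. By the theorem of the fixed part this line is a Hodge structure of
weight $0$, necessarily of type $(0,0)$. It is therefore spanned by an isogeny
\cite[4.4.3]{Del}.

It follows that over an algebraic closure of $K(X)$, the group $\Hom(A,B)$ is
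infinite cyclic, generated by an isogeny. The Galois group acts on it through a
character $\chi$ with values $\pm1$. This factors through $\pi_1(X)$, because
$\Hom(A,B)$ embeds in a stalk of $\Hom(V',V)$. Thus $A^\chi$ and $B$ are isogenous
over $K(X)$, and the isogeny extends over the normal scheme $X$.

(ii) The `if' direction is clear. Conversely, by (i) we may take $B=A^\chi$, so
that $V'=V\otimes\chi$ and $\m=\mathfrak{sl}_2$ acts diagonally. Suppose that $\chi$
is non-trivial at $x\in X(K_1)$, and take $y$ close to $x$ as in
Theorem \ref{test}. A finite \'etale cover is constant near $x$, and $[K_y:K_1]$ is
odd, so $\chi_y\ne1$. On the other hand, $V_y$ and $V_y\otimes\chi_y$ have the same
semisimplification.

If $V_y$ is reducible, its two constituents have distinct Hodge--Tate weights.
Each is then fixed by twisting with $\chi_y$, which is impossible.

If $V_y$ is irreducible, there is an invertible $J\in\End V_y$ with
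$J\sigma=\chi_y(\sigma)\sigma J$ for all $\sigma\in G_{K_y}$. It is conjugate to $-J$,
so it has two distinct eigenvalues. Its graph is a subrepresentation of $U_y$, so
by \eqref{star} it commutes with $\m_y^-$. But $\m_y^-$ consists of nilpotent
endomorphisms, and it is non-zero by Lemma \ref{zero} applied to $V$ alone. This
is a contradiction.

(iii) The character $\chi$ in (ii) cuts out $K(t,\sqrt{u(t)})$ for a squarefree
polynomial $u$. If $u$ has a root in a finite extension $L$, it takes values of odd
valuation at nearby points of $X(L)$, where $\chi$ is then non-trivial. So $u$ is
constant. It is a square because $X(K)\ne\emptyset$.
\hfill\qed

\section*{Proof of Theorem \ref{local}}

Choose $y$ in the given open set satisfying \eqref{star}, and a Galois-equivariant
isomorphism $J\colon V_y\to V'_y$. Applying \eqref{star} to its graph shows that $J$
commutes with $\m_y^-$.

(i) As $\n_y^-$ kills $V'_y\otimes\C_p$, it kills $V_y\otimes\C_p$ as well, so it is
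zero. Hence $\n=0$ by Lemma \ref{zero}. By symmetry both projections are isogenies.
The proof of Theorem \ref{abelian}(i) used only this and the equality of ranks.

(ii) Extend scalars to $\C_p$, and write $\m$ for $\m_y\otimes\C_p$. Let $h$ be the
operator on $U_y\otimes\C_p$ that acts by $a$ in degree $a$. It normalises the
semisimple algebra $\m$, so $h=h_1+h_0$ with $h_1\in\m$ and $h_0$ centralising $\m$.
The operators $h_0$ and $h_1$ commute, are semisimple with rational eigenvalues, and
preserve both summands of $U_y\otimes\C_p$.

The ideal generated by $h_1$ is all of $\m$. Otherwise some simple ideal would lie
in degree zero. By Lemma \ref{real}, $\m_{B,y}\otimes\R$ would then have a non-zero
ideal of type $(0,0)$, on which the polarisation is definite and invariant. By
(i), this would give a compact factor of $M_B(V)_\R$.

Next, let $v\ne0$ be a vector in a finite-dimensional $\m$-module, with
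$\m_y^-v=0$ and $h_1v=\lambda v$. By the Poincar\'e--Birkhoff--Witt theorem, the
eigenvalues of $h_1$ on the submodule generated by $v$ are at least $\lambda$. Their
sum is zero, as $\m$ is semisimple. So $\lambda\le0$, and if $\lambda=0$ then $h_1$,
and hence $\m$, acts as zero on this submodule.

Write $J=\sum_cJ_c$ with $[h_0,J_c]=cJ_c$. Each $J_c$ is killed by $\m_y^-$. Since $J$
commutes with $h$, we have $[h_1,J_c]=-cJ_c$. So only $c\ge0$ occur, and $J_0$
commutes with $\m$. The same holds for $J^{-1}$, whence $(J^{-1})_0J_0=1$.

Thus $V_y$ and $V'_y$ are isomorphic representations of the connected group $M$
over $\C_p$, and therefore over $\Q_p$. The preimage of $M$ in $\pi_1(X_{\bar K})$ is
open, and it gives the required cover.
\hfill\qed

\section*{An example}

Let $K=\Q_p$ with $p\ge5$. Over the $t$-line with the zeros of $4+27t^2$ removed,
consider
$$
  A\colon y^2=x^3+x+t,\qquad B\colon y^2=x^3+x .
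$$
Here $M(V)=\mathrm{SL}_2$ and $M(V')=1$. On the disc $|t|<1$ the two curves have the
same good reduction.

If $p\equiv1\bmod4$, the reduction is ordinary. The two constituents of $V_t$
depend only on the reduction, so $V$ and $V'$ have the same traces at every closed
point of the disc. Thus Theorem \ref{main} needs points outside this disc, and
in Theorem \ref{local} one cannot replace the stalks by their semisimplifications.

If $p\equiv3\bmod4$, the reduction is supersingular, and its crystalline Frobenius
satisfies $\varphi^2=-p$. The group $\Q_p[\varphi]^\times$ acts transitively on the
$\Q_p$-lines in the crystalline cohomology. So for $t\in p\Z_p$ all the filtered
$\varphi$-modules are isomorphic, and $V_t\cong V'_t$. Thus Theorem \ref{local} is
false if one uses only $K$-rational points.

\begin{remark}
The twist in Theorem \ref{abelian} cannot be removed in general. For
$q\in K^\times$ with $|q|<1$, the isogeny of Tate curves
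$\mathbb G_m/q^{2\Z}\to\mathbb G_m/q^{\Z}$ is surjective on $L$-points for every finite
$L/K$. It defines a character $\chi\ne1$ that is trivial at all closed points. Let
$A$ be a non-isotrivial elliptic curve over an open subset of
$\mathbb G_m/q^{\Z}$. Then $A$ and $A^\chi$ have isomorphic fibres at all closed
points, but they are not isogenous.
\end{remark}

\begin{thebibliography}{Sch2}

\bibitem[Ber]{Ber} V. Berkovich, \emph{Spectral theory and analytic geometry over
non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.

\bibitem[Bor]{Bor} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem[CS]{CS} A. Caraiani, P. Scholze, On the generic part of the cohomology of
compact unitary Shimura varieties, Ann. of Math. 186 (2017).

\bibitem[De1]{Del} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).

\bibitem[De2]{DM} P. Deligne, Hodge cycles on abelian varieties (notes by J. Milne),
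in Lecture Notes in Math. 900, Springer, 1982.

\bibitem[Kis]{Kis} M. Kisin, Local constancy in $p$-adic families of Galois
representations, Math. Z. 230 (1999).

\bibitem[LV]{LV} B. Lawrence, A. Venkatesh, Diophantine problems and $p$-adic period
mappings, Invent. Math. 221 (2020).

\bibitem[LZ]{LZ} R. Liu, X. Zhu, Rigidity and a Riemann--Hilbert correspondence for
$p$-adic local systems, Invent. Math. 207 (2017).

\bibitem[LT]{LT} J. Lubin, J. Tate, Formal moduli for one-parameter formal Lie groups,
Bull. Soc. Math. France 94 (1966).

\bibitem[MP]{MP} D. Maulik, B. Poonen, N\'eron--Severi groups under specialization,
Duke Math. J. 161 (2012).

\bibitem[Sai]{Sai} S. Saito, Class field theory for curves over local fields,
J. Number Theory 21 (1985).

\bibitem[Sch1]{Sch} P. Scholze, $p$-adic Hodge theory for rigid-analytic varieties,
Forum Math. Pi 1 (2013).

\bibitem[Sch2]{Sch2} P. Scholze, On torsion in the cohomology of locally symmetric
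varieties, Ann. of Math. 182 (2015).

\bibitem[Shi]{Shi} K. Shimizu, A $p$-adic monodromy theorem for de Rham local systems,
Compos. Math. 158 (2022).

\end{thebibliography}

\end{document}
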